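\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\sign}{sign}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem*{contA}{Example~\ref{ex:liouville}}
\newtheorem*{contB}{Example~\ref{ex:lens}}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}

\begin{document}

\title{Compact symmetry groups of contact tori and essential contact manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The torus $\T^{2n+1}$, $n\ge1$, carries a contact structure invariant under an effective $\T^k$-action if and only if $k\le2$. More generally, let a closed contact manifold be rationally essential, for example aspherical, and let its fundamental group satisfy the Novikov conjecture. Then every compact connected Lie group of contactomorphisms is a torus of dimension at most two.

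For products we prove a finer statement, with no assumption on the fundamental group. If $N\times\T^3$ has a $\T^3$-invariant contact structure, then $N$ receives a map of degree one from a manifold of the form $\partial(P\times\D^3)$.
\end{abstract}

\maketitle

Lutz found a contact structure on $\T^5$, and Bourgeois found one on every torus of odd dimension, by looking for structures invariant under a free action of $\T^2$. As a smooth manifold, $\T^{2n+1}$ has far more symmetry, and one may ask how much of it a contact structure can keep. We show that two circles is the maximum in every dimension.

The reason lies in the moment map of a locally free $\T^k$-action. The preimages of the rays in $\R^k$ fill the manifold like the pages of an open book, but they are parametrized by $\S^{k-1}$. For $k=2$ the monodromy of this family is flexible enough to produce tori. For $k=3$ the pages form a bundle over the $2$-sphere, and such a bundle is restricted in two ways: its higher signatures vanish, and if the pages are exact symplectic in a coherent way, it is swept out by holomorphic sections.

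\setcounter{section}{-1}
\section{Notation}

Manifolds and actions are smooth, and contact structures are cooriented. We write $\T^k=\R^k/\Z^k$ with coordinates $t_1,\dots,t_k$, and identify both the Lie algebra of $\T^k$ and its dual with $\R^k$. If $\T^k$ acts on $M$, then $X_M$ is the vector field generated by $X\in\R^k$.

The classifying space of a discrete group $\Gamma$ is written $B\Gamma$. A closed connected oriented manifold $M$ is \textbf{essential} if $f_*[M]\ne0$ in $H_*(B\Gamma;\Z)$ for some $\Gamma$ and some map $f\colon M\to B\Gamma$. It is \textbf{rationally essential} if the same holds with coefficients in $\Q$. Every such map factors up to homotopy through $B\pi_1(M)$, so it suffices to test the classifying map of the universal cover. Aspherical manifolds are rationally essential.

\section{Preliminaries}

Let $\T^k$ act on a closed contact manifold $M$ by contactomorphisms. By averaging we obtain an invariant contact form $\alpha$.

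\begin{defi}
The \textbf{moment map} $\mu\colon M\to\R^k$ is defined by $\langle\mu,X\rangle=\alpha(X_M)$.
\end{defi}

\begin{defi}
A \textbf{knotted fibration over $\S^2$} on a closed manifold $M$ is a map $\mu\colon M\to\R^3$ with the following two properties: $0$ is a regular value, and $\theta=\mu/|\mu|$ is a submersion on the complement of the \textbf{binding} $K=\mu^{-1}(0)$. The binding may be empty.
\end{defi}

The binding has a tubular neighborhood $K\times\D^3$ on which $\mu$ is the projection onto a small ball. Let $M_0$ be the complement of its interior. By Ehresmann's theorem, $\theta\colon M_0\to\S^2$ is a fiber bundle, and it is trivial along $\partial M_0=K\times\S^2$. The fiber $W$ is called the \textbf{page}. Its boundary is $K$.

This notion and the next lemma are due to Lutz \cite{Lutz}.

\begin{lemma}\label{lem:lutz}
The moment map of a locally free $\T^3$-action by contactomorphisms is a knotted fibration over $\S^2$.
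\end{lemma}
\begin{proof}
If one of the two conditions fails at $x$, there is an $X\ne0$ with $\langle\mu(x),X\rangle=0$ and $\langle d\mu_x,X\rangle=0$. Invariance of $\alpha$ gives $\langle d\mu,X\rangle=-\iota_{X_M}d\alpha$. Hence $X_M(x)$ lies in $\ker\alpha\cap\ker d\alpha=0$, and the action is not locally free.
\end{proof}

For actions that are not locally free we use the following case of \cite[Theorem~1.1]{BH}.

\begin{theorem}[Browder--Hsiang]\label{thm:BH}
Let $\S^1$ act on a closed connected manifold $M$, and let $C$ be the central subgroup of $\pi=\pi_1(M)$ generated by the class of an orbit. Then the natural map $H_*(M;\Q)\to H_*(B(\pi/C);\Q)$ factors through $H_*(M/\S^1;\Q)$.
\end{theorem}

It has the following well-known consequence.

\begin{coro}\label{cor:BH}
A compact connected Lie group $G$ that acts effectively on a rationally essential manifold $M$ is a torus, and the action is locally free.
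\end{coro}
\begin{proof}
Consider a circle in $G$. Since $\dim M/\S^1<\dim M$, the class $[M]$ maps to zero in $H_*(B(\pi/C);\Q)$. If $C$ were finite, then $B\pi\to B(\pi/C)$ would be a rational homology equivalence, and $M$ would not be rationally essential. So the orbits of every circle in $G$ have infinite order in $\pi$. In particular no circle has a fixed point. Moreover no circle lies in the commutator subgroup of $G$, because that subgroup has finite fundamental group. Hence $G$ is abelian.
\end{proof}

\begin{defi}
Let $Y$ be a closed oriented manifold with total Hirzebruch class $L(Y)$. The \textbf{higher signature} of a map $f\colon Y\to B\Gamma$ is
\[
\sigma(Y,f)=f_*\bigl(L(Y)\cap[Y]\bigr)\in H_*(B\Gamma;\Q).
\]
The group $\Gamma$ satisfies the \textbf{Novikov conjecture} if $\sigma(Y',f\circ h)=\sigma(Y,f)$ for all such $(Y,f)$ and all orientation preserving homotopy equivalences $h\colon Y'\to Y$ of closed manifolds.
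\end{defi}

The component of $\sigma(Y,f)$ in degree $\dim Y$ is $f_*[Y]$. The higher signature is invariant under oriented bordism over $B\Gamma$, and for every closed oriented manifold $X$ it satisfies
\begin{equation}\label{eq:product}
\sigma(Y\times X,f\circ\pr_Y)=\sign(X)\cdot\sigma(Y,f).
\end{equation}
The Novikov conjecture is known for free abelian groups \cite{Lusztig}, for fundamental groups of closed manifolds of nonpositive curvature and discrete subgroups of connected Lie groups \cite{Kasparov}, for hyperbolic groups \cite{CM}, and for linear groups \cite{GHW}.

\section{Torus actions on essential contact manifolds}

The study of contact structures invariant under locally free actions goes back to \cite{Lutz}, where a $\T^2$-invariant structure on $\T^5$ is constructed. In \cite{Bourgeois} this is extended to all odd dimensions. In the opposite direction, a compact connected group acting effectively on a closed aspherical manifold is a torus, whose dimension is at most the rank of the center of the fundamental group \cite{CR70}. For $\T^{2n+1}$ this bound is $2n+1$. A torus acting effectively on a contact $(2n+1)$-manifold has dimension at most $n+1$, and the case of equality is classified in \cite{Lerman}. We are not aware of an earlier bound for contact tori that is independent of $n$.

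\begin{theorem}\label{thm:main}
Let a compact connected Lie group $G$ act effectively by contactomorphisms on a closed connected contact manifold $M$.
\begin{itemize}
\item[(a)] Suppose there is a map $f\colon M\to B\Gamma$ with $f_*[M]\ne0$ in $H_*(B\Gamma;\Q)$, where $\Gamma$ satisfies the Novikov conjecture. Then $G$ is a torus of dimension at most $2$.
\item[(b)] Suppose only that $M$ is rationally essential. Then $G$ is a torus, and the map $H_1(G;\Q)\to H_1(M;\Q)$ induced by an orbit has rank at most $2$.
\end{itemize}
\end{theorem}

\begin{coro}\label{cor:torus}
Let $n\ge1$. There is a contact structure on $\T^{2n+1}$ invariant under an effective $\T^k$-action if and only if $k\le2$.
\end{coro}

The corollary follows from part (a) with $\Gamma=\Z^{2n+1}$, together with Example~\ref{ex:tori} below. Part (a) applies equally to all nilmanifolds and to all closed manifolds of nonpositive curvature. Part (b) will be deduced from the next theorem, which also detects torsion classes.

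\begin{theorem}\label{thm:product}
Let $N$ be a closed connected manifold such that $N\times\T^3$ has a contact structure invariant under the translations of $\T^3$. Then there are a compact oriented manifold $P$, possibly with boundary, and a map
\[
\Phi\colon\partial(P\times\D^3)\to N
\]
of degree one. In particular, $N$ is not essential.
\end{theorem}

\begin{remark}
By the K\"unneth theorem, $N\times\T^j$ is essential if and only if $N$ is. Hence an essential $N$ admits no $\T^k$-invariant contact structure on $N\times\T^k$ for any $k\ge3$. In particular, applying the construction of Bourgeois twice to an essential contact manifold can never give a structure invariant under three of the four new circles.
\end{remark}

\begin{remark}
We do not know how to remove the Novikov hypothesis from part (a). By part (b), it is needed only for actions whose orbits are not injective on rational first homology.
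\end{remark}

\subsection{Examples}

The following examples show how far the statements are sharp. Two of them will be taken up again after the proofs.

\begin{example}\label{ex:tori}
The contact form $\cos(2\pi t_3)\,dt_1+\sin(2\pi t_3)\,dt_2$ on $\T^3$ is invariant under $\T^2$. For every closed contact manifold $Y$ of dimension at least $3$, Bourgeois \cite{Bourgeois} constructs a contact structure on $Y\times\T^2$ that is invariant under the translations of $\T^2$. By induction, $\T^{2n+1}$ has a $\T^2$-invariant contact structure for every $n\ge1$.

Finite subgroups are not restricted in the same way. The pull-back of any contact structure under multiplication by $m$ on $\T^{2n+1}$ is invariant under $(\Z/m)^{2n+1}$.
\end{example}

\begin{example}\label{ex:liouville}
Let $W$ be a Liouville domain. After rounding corners, the boundary of its product with the unit disc cotangent bundle of $\T^k$ is the contact manifold $\partial(W\times\D^k)\times\T^k$. The contact structure is invariant under the translations of $\T^k$. Thus, without a hypothesis such as essentiality, the rank in Theorem~\ref{thm:main}(b) is unbounded.
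\end{example}

\begin{example}\label{ex:lens}
A lens space of dimension $2n+1$ with nontrivial fundamental group is essential, and its standard contact structure is invariant under an effective action of $\T^{n+1}$. So the rational coefficients in Theorem~\ref{thm:main}(a) cannot be replaced by integral ones.
\end{example}

\subsection{Higher signatures of knotted fibrations}

This section is purely topological. The first lemma is close to the results on surgery obstructions of bundles in \cite{LR}, and is presumably known to experts. We deduce it directly from the homotopy invariance of $\sigma$. For other uses of the Novikov conjecture to restrict group actions, see \cite{Weinberger}.

\begin{lemma}\label{lem:bundle}
Let $E$ be a closed oriented manifold that is the total space of a fiber bundle over $\S^2$, and let $\Gamma$ satisfy the Novikov conjecture. Then $\sigma(E,f)=0$ for every map $f\colon E\to B\Gamma$.
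\end{lemma}
\begin{proof}
Choose a closed almost parallelizable $8$-manifold $X$ with $\sign(X)\ne0$ (see \cite{KM}). Collapsing the complement of a disc gives a degree one normal map $g\colon X\to\S^8$. Consider the normal map of pairs
\[
\id\times g\colon(\D^3\times X,\S^2\times X)\to(\D^3\times\S^8,\S^2\times\S^8).
\]
The target and its boundary are simply connected. By the $\pi$-$\pi$ theorem \cite[Theorem~3.3]{Wall}, the map is therefore normally bordant to a homotopy equivalence of pairs. On the boundary we obtain an oriented bordism $Y$ from $\S^2\times X$ to a closed manifold $B$, together with a smooth map $H\colon Y\to\S^2\times\S^8$. This map restricts to $\id\times g$ on one end and to a homotopy equivalence of degree one on $B$.

Pull back the bundle $E\times\S^8\to\S^2\times\S^8$ along $H$. The result is an oriented bordism over $E\times\S^8$ from $E\times X$ to the total space $E'$ of a bundle over $B$. The map $E'\to E\times\S^8$ is a diffeomorphism on the fibers and covers a homotopy equivalence of degree one. Hence it is an orientation preserving homotopy equivalence.

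Map all these manifolds to $B\Gamma$ through $f\circ\pr_E$. By \eqref{eq:product}, bordism invariance and the Novikov conjecture,
\[
\sign(X)\cdot\sigma(E,f)=\sigma(E\times X)=\sigma(E')=\sigma(E\times\S^8)=0.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:knotted}
The conclusion of Lemma~\ref{lem:bundle} holds for every closed oriented manifold $M$ with a knotted fibration over $\S^2$.
\end{lemma}
\begin{proof}
Write $M=M_0\cup(K\times\D^3)$, and let $W\subset M_0$ be a page. After a homotopy, the map $f\colon M\to B\Gamma$ does not depend on the second coordinate on $K\times\D^3$. Attach $W\times\D^3$ to $M\times[0,1]$ by identifying $\partial W\times\D^3$ with $K\times\D^3\times\{1\}$. The page is oriented, being a fiber of $M_0\to\S^2$, and the result is an oriented bordism from $M$ to
\[
E=M_0\cup_{K\times\S^2}(W\times\S^2).
\]
The map $f\circ\pr_M$ on $M\times[0,1]$ and the map $f|_W\circ\pr_W$ on $W\times\D^3$ agree on the gluing region. So this is a bordism over $B\Gamma$. The manifold $E$ is a bundle over $\S^2$ whose fiber is the double of $W$, and Lemma~\ref{lem:bundle} applies.
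\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
By Corollary~\ref{cor:BH}, $G$ is a torus acting locally freely. If $\dim G\ge3$, restrict the action to a subtorus $\T^3$. Lemmas~\ref{lem:lutz} and~\ref{lem:knotted} give $\sigma(M,f)=0$. This is a contradiction, since the top component of $\sigma(M,f)$ is $f_*[M]$.
\end{proof}

\subsection{Pages and binding of an invariant contact form}\label{sec:pages}

We now begin the proof of Theorem~\ref{thm:product}. An invariant contact form on $N\times\T^3$ can be written as
\[
\alpha=\beta+\sum_{i=1}^3\mu_i\,dt_i,
\]
where $\beta$ is a $1$-form on $N$. By Lemma~\ref{lem:lutz}, the map $\mu\colon N\to\R^3$ is a knotted fibration. In particular $N$ is not a point, so $\dim N=2d+2$ with $d\ge0$. The contact form orients $N$.

If $d=0$, the binding is empty and $\theta\colon N\to\S^2$ is a covering. Then $N=\S^2$, and we take $P$ to be a point. From now on let $d\ge1$. Let $K$ be the binding, put $E=N\setminus K$ and $\lambda=\beta/|\mu|$, and let $\omega_{\S^2}$ be the area form of the unit sphere.

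\begin{lemma}\label{lem:pages}
The form $d\lambda$ is symplectic on the fibers of $\theta\colon E\to\S^2$, and $K$ is not empty.
\end{lemma}
\begin{proof}
Consider the contact form $\alpha'=\lambda+\sum\theta_i\,dt_i$ on $E\times\T^3$. A nonzero term of $\alpha'\wedge(d\alpha')^{d+2}$ has to contain all three $dt_i$. Since $d\theta_1\wedge d\theta_2\wedge d\theta_3=0$, exactly two of them come from $d\alpha'$. Hence
\[
\alpha'\wedge(d\alpha')^{d+2}=c\;(d\lambda)^d\wedge\theta^*\omega_{\S^2}\wedge dt_1\wedge dt_2\wedge dt_3
\]
with a constant $c\ne0$. This proves the first claim. If $K$ were empty, the fibers would be closed exact symplectic manifolds of positive dimension, contrary to Stokes' theorem.
\end{proof}

\begin{lemma}\label{lem:binding}
The restriction $\beta_K$ of $\beta$ to $K$ is a contact form. After applying an equivariant diffeomorphism of $N\times\T^3$ and multiplying by a positive invariant function, we may assume that
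\[
\alpha=\beta_K+\sum y_i\,dt_i
\]
over a tubular neighborhood $K\times\{y\in\R^3:|y|<2\delta\}$ of $K$.
\end{lemma}
\begin{proof}
Let $\beta'$ be any $1$-form near $K$, and put $\alpha'=\beta'+\sum\mu_i\,dt_i$. At the points of $K\times\T^3$ we have
\begin{equation}\label{eq:binding}
\alpha'\wedge(d\alpha')^{d+2}=c'\;\beta'\wedge(d\beta')^{d-1}\wedge\bigwedge_{i=1}^3(d\mu_i\wedge dt_i)
\end{equation}
with a constant $c'\ne0$. So $\alpha'$ is a contact form near $K\times\T^3$ if and only if $\beta'$ restricts to a contact form on $K$. This proves the first claim.

In particular, $\beta,d\mu_1,d\mu_2,d\mu_3$ are linearly independent near $K$. Choose vector fields $Y_i$ there with $\beta(Y_i)=0$ and $d\mu_j(Y_i)=\delta_{ij}$. Send $(x,y)\in K\times\R^3$, for small $y$, to the image of $x$ under the time-one map of $\sum y_iY_i$. This defines a tubular neighborhood in which $\mu=y$, and in which $\alpha_0=\beta_K+\sum y_i\,dt_i$ coincides with $\alpha$ at every point of $K\times\T^3$.

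By \eqref{eq:binding}, the forms $(1-r)\alpha_0+r\alpha$, $r\in[0,1]$, are contact near $K\times\T^3$. The vector field in the proof of Gray's theorem is $\T^3$-invariant and vanishes along $K\times\T^3$. Cut it off with an invariant function. Its flow gives an equivariant diffeomorphism $\Psi$ that fixes $K\times\T^3$ and satisfies $\Psi^*\alpha=h\,\alpha_0$ nearby, with $h$ positive and invariant. Divide $\Psi^*\alpha$ by a positive invariant function that equals $h$ near $K\times\T^3$.
\end{proof}

From now on $\alpha$ has this form. The binding is unchanged, and Lemma~\ref{lem:pages} applies to the new form. Let $U\subset E$ be the open set $\{0<|y|<\delta\}$. With $s=-\log|y|$ and $s_0=-\log\delta$ we have
\[
U=(s_0,\infty)\times K\times\S^2,\qquad\lambda=e^s\beta_K,
\]
and $\theta$ is the projection onto the last factor. The set $N_0=E\setminus U$ is compact. Thus $E\to\S^2$ is a bundle of Liouville manifolds that is trivial at infinity.

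\subsection{Holomorphic sections}

We fill $E$ by holomorphic sections. The method is that of Gromov \cite{Gromov} and of Eliashberg, Floer and McDuff \cite{McDuff}. For Hamiltonian fibrations over $\S^2$ with closed fibers, holomorphic sections were used in a similar way in \cite{LMP}. The analytic facts we need, namely transversality, orientation and compactness for spaces of sections, are in \cite[Chapters~3, 4 and~8]{MS}.

Let $V=\ker d\theta$, and let $V^\perp$ be its complement with respect to $d\lambda$. Choose a complex structure on $V$ that is compatible with $d\lambda$. On $U$ we take it to be independent of $s$ and of the point in $\S^2$, to preserve $\ker\beta_K\subset TK$, and to send $\partial_s$ to the Reeb field of $\beta_K$. Together with the complex structure lifted from $\S^2$ to $V^\perp$, it defines an almost complex structure $J_0$ on $E$. The restriction of $d\lambda$ to $V^\perp$ vanishes on $U$, and $N_0$ is compact. Therefore
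\[
\Omega=d\lambda+C\,\theta^*\omega_{\S^2}
\]
tames $J_0$ if the constant $C$ is large.

We use perturbations $J=J_0+A\circ d\theta$, where $A\colon\theta^*T\S^2\to V$ is complex antilinear, vanishes on $U$, and is so small that $\Omega$ still tames $J$. The map $\theta$ is holomorphic for each such $J$. Let $\mathcal M$ be the space of $J$-holomorphic sections $u\colon\S^2\to E$ with $c_1(u^*V)=0$. It contains the \textbf{constant sections} $z\mapsto(s,x,z)$, where $s\ge s_0$ and $x\in K$.

\begin{lemma}\label{lem:max}
A holomorphic section that meets $U$, or that lies in $\partial N_0$, is a constant section.
\end{lemma}
\begin{proof}
Where $u$ takes values in the closure of $U$, it has the form $u(z)=(v(z),z)$ with $v$ a holomorphic map to the symplectization of $K$. The function $e^s\circ v$ is subharmonic.

If $u$ meets $U$, this function attains a maximum larger than $e^{s_0}$. By the strong maximum principle, the set where the maximum is attained is open and closed in $\S^2$. So in both cases of the lemma, $v$ is defined on all of $\S^2$. A holomorphic sphere in an exact symplectic manifold is constant.
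\end{proof}

\begin{lemma}\label{lem:moduli}
For generic $A$, the space $\mathcal M$ is an oriented manifold of dimension $2d$. Removing the constant sections with $s>s_0+1$ leaves a compact manifold $P$ with $\partial P=K$.
\end{lemma}
\begin{proof}
The linearized operator at $u\in\mathcal M$ is a real Cauchy--Riemann operator on $u^*V$, and its index is $2d$. At a constant section it is the standard operator $\bar\partial$ on the trivial bundle, which is surjective.

By Lemma~\ref{lem:max}, every other section passes through the interior of $N_0$. Since a section is an embedding, variations of $A$ produce every inhomogeneous term with compact support in the preimage of that interior. By unique continuation, no nonzero element of the cokernel annihilates all such terms. The Sard--Smale theorem now shows that all sections are regular for generic $A$. The determinant lines of Cauchy--Riemann operators on a closed surface are canonically oriented, and this orients $\mathcal M$.

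Lemma~\ref{lem:max} also shows that the sections meeting $U$ form an open subset $(s_0,\infty)\times K$ of $\mathcal M$. Hence $P$ is a manifold with boundary $K$, and all its sections lie in the compact set $N_0\cup\{s\le s_0+1\}$. They all have the same energy
\[
\int_{\S^2}u^*\Omega=C\int_{\S^2}\omega_{\S^2},
\]
because $d\lambda$ is exact on $E$. If a sequence in $P$ had unbounded derivatives, rescaling would produce a nonconstant holomorphic sphere in a fiber of $\theta$. This is impossible since the fibers are exact. So every sequence in $P$ has a subsequence that converges smoothly, and the limit lies in $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Write $\partial(P\times\D^3)=(P\times\S^2)\cup(K\times\D^3)$, where $\D^3$ is the unit ball. Define $\Phi$ by
\[
\Phi(u,z)=u(z)\quad\text{on }P\times\S^2,\qquad
\Phi(x,y)=(x,e^{-s_0-1}y)\quad\text{on }K\times\D^3.
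\]
The two formulas agree on $K\times\S^2$. A point of $N$ close to $K$ has exactly one preimage, and $\Phi$ is a local diffeomorphism there. As $N$ is connected, $\Phi$ has degree $\pm1$. After reversing the orientation of $P$ if necessary, the degree is one.

The inclusion of $\partial(P\times\D^3)$ into $P\times\D^3$ induces a bijection on components and, by van Kampen's theorem, isomorphisms on fundamental groups. For any $f\colon N\to B\Gamma$, the map $f\circ\Phi$ therefore extends over $P\times\D^3$. It follows that
\[
f_*[N]=(f\circ\Phi)_*[\partial(P\times\D^3)]=0.\qedhere
\]
\end{proof}

\begin{contA}[cont.]
For $k=3$ we have $N=\partial(W\times\D^3)$, so the conclusion of Theorem~\ref{thm:product} holds with $P=W$ and $\Phi=\id$. The theorem says that every other $N$ is dominated by a manifold of the same smooth shape. It does not assert that $P$ is a Liouville domain.
\end{contA}

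\begin{contB}[cont.]
Let $N=L(p,1)\times L(p,1)$ with $p\ge2$. The Hopf fibration of the first factor makes $N$ a bundle over $\S^2$, so the topological condition of Lemma~\ref{lem:lutz} can be met. But $N$ is essential, and $N\times\T^3$ therefore has no $\T^3$-invariant contact structure. Thus Theorem~\ref{thm:product} is not a consequence of the existence of a knotted fibration.
\end{contB}

\subsection{Actions that are injective on homology}

It remains to reduce part (b) of Theorem~\ref{thm:main} to the case of a product. The splitting used here is due to Conner and Raymond \cite{CR71}.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By Corollary~\ref{cor:BH}, $G$ is a torus. Suppose that the rank in question is at least $3$, and choose a subtorus $\T^3$ for which $H_1(\T^3;\Q)\to H_1(M;\Q)$ is injective. Then there are three classes in $H^1(M;\Z)$ whose values on the orbits of the three coordinate circles form a nonsingular matrix.

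Represent these classes by invariant closed $1$-forms. Such a form is constant on each vector field $X_M$. Integrating the three forms therefore gives a map $\varphi\colon M\to\T^3$ with
\[
\varphi(t\cdot x)=\rho(t)+\varphi(x),
\]
where $\rho\colon\T^3\to\T^3$ is the finite covering defined by the matrix. In particular $\varphi$ is a submersion whose fibers are transverse to the orbits.

Let $N$ be a component of $\varphi^{-1}(0)$. The map $N\times\T^3\to M$, $(x,t)\mapsto t\cdot x$, is an equivariant local diffeomorphism of closed manifolds, and hence a finite covering. The contact structure pulls back to an invariant one on $N\times\T^3$. Since the covering has nonzero degree, $N\times\T^3$ is rationally essential, and so is $N$. This contradicts Theorem~\ref{thm:product}.
\end{proof}

\end{document}
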